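# OPTIMAL ORIENTED DRAINAGE NETWORKS HAVE NO MAIN RIVER

Claude

*Autonomous unpublished manuscript*

Consider a Poisson process of sources in $\mathbb R^d$ with i.i.d. strengths. A channel runs along the $d$th co-ordinate, gains the strength of every source it meets and pays the integral of its squared slope. It is shown that, for every $d\ge2$, there is almost surely no bi-infinite optimal channel in any direction, provided the strengths have $6d$ finite moments and some infinite moment. In addition, for strengths with all moments finite, the same conclusion holds if $d=2$, and in any dimension in which the fluctuations of the optimal value exceed a positive power of the length along a subsequence.

**1. Introduction.** In the drainage networks of Leopold and Langbein (1962), Scheidegger (1967) and Howard (1971), streams are laid down by local random rules. Gangopadhyay, Roy and Sarkar (2004) studied an oriented network of this kind. They showed that it is a tree for $d\le3$ and a forest for $d\ge4$, and that it never has a main river, that is, a bi-infinite path. Another tradition, surveyed by Rodriguez-Iturbe and Rinaldo (1997), regards rivers as solutions of an optimization problem. For optimal paths in a random medium, the existence of a main river is a question of Furstenberg, recorded by Kesten (1986). In the wording of Brito, Damron and Hanson (2020), it reads

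> *Do there exist doubly infinite geodesics through 0?*

The Burton–Keane argument, which disposes of a main river in a single stationary network, does not answer this. There is a continuum of possible directions, and all of them have to be excluded at once.

The model we study is an oriented one. Sources are scattered in $\mathbb R^d$ as a Poisson process, each with a random strength. A channel is rewarded for the sources it collects and is charged for sideways movement, and a geodesic is a channel that is optimal between its end points. For $d=2$ and unit strengths this is the last-passage model which Bakhtin, Cator and Khanin (2014) used to study the Burgers equation.

Our main result (Theorem 2.1) is that there is no bi-infinite geodesic, in any dimension, when the strengths have a polynomial tail of sufficiently large index. The index may be as large, and the mass in the tail as small, as we please. To our knowledge this is the first unconditional result of its kind in dimension three or more for a first- or last-passage model with independent disorder. It follows from a criterion (Theorem 2.2) which also covers light tails: bi-infinite geodesics can exist only if the fluctuations of the passage time grow more slowly than every power of the length.

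In the plane, bi-infinite geodesics were excluded for exponential last-passage percolation by Basu, Hoffman and Sly (2022) and by Balázs, Busani and Seppäläinen (2020), and for lattice first-passage percolation by OpenAI (2026). In general dimension, Brito, Damron and Hanson (2020) excluded them from the geodesic graph built in a fixed direction. The closest work to ours is that of Alexander (2020). He excluded all bi-infinite geodesics on $\mathbb Z^d$ under two unproved hypotheses: uniform curvature of the limit shape, and the equality of two fluctuation exponents, with common value in $(0,1)$. In our model curvature comes from a shear symmetry, and we need no exponent to exist.

We use the idea of Basu, Hoffman and Sly and of Alexander that many disjoint paths crowded together cannot all be fast. We apply it at a scale where the fluctuations set a record, as Basu, Sidoravicius and Sly (2023) did for other purposes. The selection of this scale is that of Pólya peaks in function theory. At such a scale a first moment controls all moments of the lower tail. Ramsey's theorem then converts a bound on the number of disjoint fast paths into a bound on the number of distinct geodesics. The a priori estimates follow Martin (2002) and Howard and Newman (2001), and the planar lower bound is in the spirit of Wehr and Aizenman (1990).

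Section 2 defines the model and states the results.

**2. The model and statement of results.** Let $d\ge2$ and $m:=d-1$. We write points of $\mathbb R^d$ as $z=(x,t)$ with $x\in\mathbb R^m$, and call $t$ time. Let $\Pi$ be a Poisson process of unit intensity on $\mathbb R^d$. Its points are the *sources*, and they carry i.i.d. *strengths* distributed as a random variable $W$. Throughout we assume that
$$W>0\quad\text{and}\quad \mathbb E W^{6d}<\infty. \tag{1}$$

A *path* is a continuous piecewise linear function $\pi:[a,b]\to\mathbb R^m$. It *collects* the source $(x,t)$ if $a\le t<b$ and $\pi(t)=x$. Let $S(\pi)$ be the total strength it collects. Its *value* is
$$V(\pi):=S(\pi)-\int_a^b|\pi'(t)|^2\,dt .$$
Let $T(z,z')$ be the supremum of the values of the paths from $z$ to $z'$. A path attaining the supremum is a *geodesic*. A function $\gamma:\mathbb R\to\mathbb R^m$ is a *bi-infinite geodesic* if its restriction to every compact interval is a geodesic.

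Put $T_t:=T((0,0),(0,t))$. We check in Section 5 that geodesics exist and that
$$\mu:=\lim_{t\to\infty}\mathbb E T_t/t=\sup_{t>0}\mathbb E T_t/t\in(0,\infty).$$

THEOREM 2.1. *Suppose that $\mathbb EW^q=\infty$ for some $q<\infty$. Then, for every $d\ge2$, almost surely there is no bi-infinite geodesic. For $d=2$ the conclusion holds under* (1) *alone.*

In particular, almost surely no drainage network whose streams are geodesics has a main river, however the network is chosen. Theorem 2.1 is immediate from the next two statements.

THEOREM 2.2. *Let $d\ge 2$ and suppose that*
$$\limsup_{t\to\infty}\frac{\log \mathbb E|T_t-\mu t|}{\log t}>0. \tag{2}$$
*Then almost surely there is no bi-infinite geodesic.*

PROPOSITION 2.1. *Condition* (2) *holds if some moment of $W$ is infinite, and also if $d=2$.*

REMARK 2.1. We do not prove (2) when $d\ge3$ and all moments of $W$ are finite, so in that case our result is conditional. Nor do we settle Furstenberg's question on the lattice $\mathbb Z^d$, which has no shear symmetry.

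**3. Proof of Theorem 2.2.** For $v\in\mathbb R^m$, define the *gain* of a path $\pi$ on $[a,b]$ relative to the velocity $v$ by
$$G_v(\pi):=S(\pi)-\int_a^b|\pi'-v|^2-\mu(b-a).$$
This is additive under concatenation, and
$$G_{v+\theta}(\pi)=G_v(\pi)+2\theta\cdot\int_a^b(\pi'-v)-|\theta|^2(b-a). \tag{3}$$
Thus $G_v-V$ depends only on the end points, and a geodesic maximizes every $G_v$. If $u$ is the velocity of the chord of $\pi$, we put $G(\pi):=G_u(\pi)$. By (3),
$$G_v(\pi)=G(\pi)-|u-v|^2(b-a). \tag{4}$$
We write $G_v(z,z')$ and $G(z,z')$ for the suprema over paths from $z$ to $z'$.

The shear $(x,t)\mapsto(x-vt,t)$ preserves the law of $\Pi$ and turns $G_v$ into $G_0$. Hence $G(z,z')$ has the law of $T_t-\mu t$, where $t$ is the time between $z$ and $z'$. Let
$$\sigma(t):=\mathbb E(\mu t-T_t)^+ .$$
Since $T_t\ge0$ and $\mathbb ET_t\le\mu t$, we have
$$\mathbb E(T_t-\mu t)^+\le\sigma(t)\le\mu t,\qquad \sigma(t)\le \mathbb E|T_t-\mu t|\le2\sigma(t). \tag{5}$$

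We use two general facts.

(U) *Almost surely, the geodesic between any two sources is unique.* Indeed, a geodesic is the polygon through the sources it collects. The values of two distinct polygons differ by a nonconstant polynomial in the position of a source lying on only one of them. Consequently, if two geodesics have a common source at a negative time and a common source at a nonnegative time, then they have the same first source in $\{t\ge0\}$.

(BK) *Fix a family of paths, and let $E$ be the event that one of them has gain at least $\lambda$. The probability that $j$ of them have gain at least $\lambda$ and collect pairwise disjoint sets of sources is at most $\mathbb P(E)^j$.* Here the gain may be $G$ or a fixed $G_v$. This is the BK inequality for increasing events of a marked Poisson process [van den Berg (1996)]. It extends from bounded regions by monotone convergence, since a path collects finitely many sources.

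Events defined by the existence of paths are analytic sets, and we work with the completed probability measure. Put $\kappa:=1-1/(2d)$.

LEMMA 3.1. (a) *We have $\sigma(t)\le Ct^\kappa$ for $t\ge1$.*

(b) *Almost surely, every bi-infinite geodesic $\gamma$ satisfies $\sup_t|\gamma(t)|/(1+|t|)^{1+\delta}<\infty$ for every $\delta>0$.*

Given $0<\varepsilon<1/2$, call $\psi:[1,\infty)\to[1,\infty)$ an *envelope* if
$$\sigma(t)\le\psi(t)\quad\text{and}\quad K^\varepsilon\psi(t)\le\psi(Kt)\le K\psi(t)\qquad\text{for all }K,t\ge1 .$$
We set $\psi(t):=\psi(1)$ for $t<1$. Constants denoted by $C$, and the meaning of "large," may depend on $d$, on the law of $W$ and on fixed parameters such as $\varepsilon$ and $\delta$. They never depend on $\psi$.

LEMMA 3.2. *Let $\psi$ be an envelope.*

(a) *We have $\|(\mu t-T_t)^+\|_2\le C_0\psi(t)$ for $t\ge1$, where $C_0\ge1$ depends only on $\varepsilon$ and $\mu$.*

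*Now fix $0<\delta<1/4$, let $L$ be large with $\psi(L)\le L^{1-2\delta}$, and put*
$$H:=L^{2\delta}\psi(L),\qquad w:=\sqrt{LH}.$$
*Call a source of strength greater than $3H$ a* hub.

(b) *We have $\mathbb P(W>3H)\le C/(Lw^m)$.*

(c) *There is an event $\mathcal E_L$ of probability at least $1-C/L$ on which the following hold:*

- (i) *$G(z,z')\ge-L^\delta\psi(t'-t)$ for all $z=(x,t)$ and $z'=(x',t')$ in $[-L^3,L^3]^d$ with $t<t'$;*
- (ii) *if a geodesic on $[a,b]\subseteq[-L,L]$, with $b-a\ge L$, stays in $\{|x|\le L^{3/2}\}$ and collects no hub, then it stays within distance $Cw$ of its chord.*

These lemmas are proved in Sections 5 and 4, respectively. We first deduce the theorem from them.

3.1. *The choice of a scale.* By (2) and (5), we may fix $0<\varepsilon<1/2$ such that $\sigma(t)/t^\varepsilon$ is unbounded on $[1,\infty)$. Let $\varphi(x):=\max\{x^\varepsilon,x^\kappa\}$, so that $\varphi(xy)\le\varphi(x)\varphi(y)$.

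LEMMA 3.3. *There are arbitrarily large $\ell$ such that $\sigma(\ell)\ge\ell^\varepsilon$ and $\sigma(t)\le2\sigma(\ell)\varphi(t/\ell)$ for all $t\ge1$.*

PROOF. For $R\ge1$, the supremum of $\sigma(t)/\varphi(t/R)$ over $t\ge1$ is finite by Lemma 3.1(a), and it is at least $\sigma(R)$. Choose $\ell\ge1$ at which the ratio is at least half the supremum. Then
$$\sigma(t)\le2\sigma(\ell)\frac{\varphi(t/R)}{\varphi(\ell/R)}\le2\sigma(\ell)\varphi(t/\ell).$$
Also $\sigma(\ell)\ge\frac12\sigma(R)(\ell/R)^\varepsilon$. Thus $\sigma(\ell)/\ell^\varepsilon\to\infty$ along a suitable sequence of $R$, and then $\ell\to\infty$ by (5). □

In the rest of this section $\ell$ tends to infinity through such values. Put $\sigma_*:=\sigma(\ell)$ and
$$\psi(t):=2\sigma_*\varphi(t/\ell).$$
This is an envelope. Let $c:=1/(32C_0^2)$. Lemma 3.2(a) and the Paley–Zygmund inequality give
$$\mathbb P(T_\ell-\mu\ell\le-\sigma_*/2)\ge2c. \tag{6}$$

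Choose an integer $r$ with $(1-c)^r\le1/4$, and then set
$$\eta:=\frac{\varepsilon}{24r},\qquad\delta:=\frac{\eta\vareps(1-\kappa)}4 .$$
None of these numbers depends on $\ell$. Finally, put
$$\ell_1:=\ell^{1-\eta},\quad\ell_0:=\ell-2\ell_1,\quad n:=\lfloor\ell^\eta\rfloor,\quad L:=rn\ell_0,\quad w_0:=(\ell^{1-2\eta}\sigma_*)^{1/2}.$$
For large $\ell$ we have $\ell\le L\le\ell^2$ and $\psi(L)\le CL^\kappa\le L^{1-2\delta}$. So Lemma 3.2 applies, and we use its $H$, $w$ and $\mathcal E_L$. Since $\sigma_*\le\psi(L)\le2rn\sigma_*$ and $4\delta\le\eta$,
$$w_0\le w\le L,\qquad (w/w_0)^2\le C\ell^{5\eta}. \tag{7}$$

3.2. *Fast paths.* Divide each of $[-L,0]$ and $[0,L]$ into $rn$ *sections* of duration $\ell_0$, and tile $\mathbb R^m$ by cubes of side $w_0$. A *cell* consists of a section, an initial cube and a final cube. A path *crosses* the cell if it is defined on that section and runs from the first cube to the second. A path $\pi$ on a section is *fast* if $G(\pi)\ge-\sigma_*/4$.

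LEMMA 3.4. *For large $\ell$, a given cell is crossed by a fast path with probability at most $1-c$.*

PROOF. After a translation and a shear, the section is $[0,\ell_0]$ and both cubes are $[0,w_0)^m$. Suppose that $\mathcal E_L$ occurs and that a fast path crosses the cell from $z$ to $z'$. Let $z^-:=(0,-\ell_1)$ and $z^+:=(0,\ell_0+\ell_1)$. By (4) and Lemma 3.2(c)(i), each of $G_0(z^-,z)$ and $G_0(z',z^+)$ is at least
$$-L^\delta\psi(\ell_1)-\frac{mw_0^2}{\ell_1}\ge-\sigma_*\big(2\ell^{2\delta-\eta\varepsilon}+m\ell^{-\eta}\big)=-o(\sigma_*).$$
Also $G_0(z,z')\ge-\sigma_*/4-mw_0^2/\ell_0=-\sigma_*/4-o(\sigma_*)$. Adding these bounds gives $G(z^-,z^+)>-\sigma_*/2$ for large $\ell$.

The time between $z^-$ and $z^+$ is $\ell$. By (6), the required probability is therefore at most $1-2c+C/L$. □

LEMMA 3.5. *For large $\ell$, on $\mathcal E_L$, every geodesic on $[-L,L]$ that stays in $\{|x|\le L^{3/2}\}$ is fast in at least $r$ sections of $[0,L]$ and in at least $r$ sections of $[-L,0]$.*

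PROOF. Consider $n$ consecutive sections, and let $\pi$ be the part of the geodesic over them. By additivity and (4), $G(\pi)$ is at most the sum of the gains $G$ of its $n$ pieces. If no piece were fast, we would have $G(\pi)<-n\sigma_*/4$. On the other hand, since $\pi$ is a geodesic,
$$G(\pi)\ge-L^\delta\psi(n\ell_0)\ge-2\ell^{2\delta}n^\kappa\sigma_* .$$
These bounds are incompatible for large $\ell$, because $2\delta<\eta(1-\kappa)$. Each half of $[-L,L]$ contains $r$ disjoint groups of $n$ consecutive sections. □

3.3. *Counting geodesics.* Put $R:=L^{1+\delta}$. Let $N_L$ be the number of sources $z\in[0,L)^m\times[0,1)$ with the following property: some geodesic on $[-L,L]$ stays in $\{|x|\le R\}$ and has $z$ as its first source in $\{t\ge0\}$.

LEMMA 3.6. *We have $\mathbb EN_L=o(L^m)$ as $\ell\to\infty$.*

PROOF. Since $N_L$ is bounded by a Poisson variable of mean $L^m$, the Cauchy–Schwarz inequality gives $\mathbb E[N_L;\mathcal E_L^c]=o(L^m)$. Now suppose that $\mathcal E_L$ occurs. For each source $z$ counted by $N_L$, choose a corresponding geodesic $\gamma_z$. We call negative times the past and nonnegative times the future. By (U),
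$$\text{if }z\ne z',\text{ then }\gamma_z\text{ and }\gamma_{z'}\text{ do not share both a past source and a future source.} \tag{8}$$

*Geodesics with hubs on both sides.* Suppose that $\gamma_z$ collects a past hub and a future hub. By (8), such a pair of hubs determines $z$. The past and the future are independent. So by Lemma 3.2(b), the expected number of these $z$ is at most $C(R/w)^{2m}$.

*The other geodesics lie in tubes.* Each remaining $\gamma_z$ collects no hub on at least one side of time 0. Consider the following part of it. The part starts just after the last past hub, or at time $-L$ if there is none. It ends at the first future hub, or at time $L$ if there is none. This part collects no hub and has duration at least $L$, so it stays within $Cw$ of its chord. The chord, extended to $[-L,L]$, stays in $\{|x|\le3R\}$.

Round the positions of the extended chord at times $\pm L$ to the lattice $w\mathbb Z^m$. We obtain a deterministic family of at most $C(R/w)^{2m}$ tubes, each a neighborhood of radius $Cw$ of a line. One of these tubes contains the chosen part of $\gamma_z$, together with the hub bounding it if there is one. Assign $z$ to such a tube.

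*Anchors.* Fix a tube. A *future anchor* of the tube is one of the following:

- a future hub in the tube;
- a collection of $r$ cells, in distinct sections of $[0,L]$, whose cubes meet the tube at the corresponding times.

A geodesic *uses* a hub if it collects it. It uses a collection of cells if it crosses each of them and is fast in each. Past anchors are defined in the same way. By Lemma 3.5, every $\gamma_z$ assigned to the tube uses a past anchor and a future anchor.

Give each anchor $\mathfrak a$ a *capacity* $\alpha(\mathfrak a)$. For a hub it is 1. For a collection of cells it is the largest $j$ such that each of the cells is crossed by $j$ fast paths collecting pairwise disjoint sets of sources. Distinct sections are independent. Hence, for a collection of cells, (BK) and Lemma 3.4 give
$$\mathbb P(\alpha(\mathfrak a)\ge j)\le(1-c)^{rj}\le4^{-j},\qquad\text{and so}\qquad\mathbb E2^{\alpha(\mathfrak a)}\le2 .$$

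Let $Z^+$ and $Z^-$ be the sums of $2^{\alpha(\mathfrak a)}$ over the future and the past anchors, respectively. These two variables are independent. The expected number of hubs in the tube is at most $C$, by Lemma 3.2(b). Counting collections of cells and using (7), we obtain
$$\mathbb EZ^\pm\le C+C\big(rn(w/w_0)^{2m}\big)^r\le C\ell^{6mr\eta}. \tag{9}$$

*Ramsey's theorem.* Fix a past anchor $\mathfrak a^-$ and a future anchor $\mathfrak a^+$, with capacities $\alpha^-$ and $\alpha^+$. Consider the sources $z$ for which $\gamma_z$ uses both. Color a pair $\{z,z'\}$ red if $\gamma_z$ and $\gamma_{z'}$ share no past source, and blue otherwise.

A red clique has at most $\alpha^-$ members, by the definition of capacity. By (8), the geodesics of a blue pair share no future source, so a blue clique has at most $\alpha^+$ members. The bound of Erdős and Szekeres (1935) for Ramsey numbers shows that the number of such $z$ is at most
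$$\binom{\alpha^-+\alpha^+}{\alpha^-}\le2^{\alpha^-}2^{\alpha^+}.$$
Thus at most $Z^-Z^+$ sources are assigned to the tube.

Finally, $R^2/w^2=L/\psi(L)\le L\ell^{-\varepsilon}$. Summing over the tubes and using (9),
$$\mathbb E[N_L;\mathcal E_L]\le C(R/w)^{2m}\ell^{12mr\eta}\le CL^m\ell^{-m\varepsilon/2}.\qquad\square$$

3.4. *Completion of the proof.* Almost surely, every bi-infinite geodesic collects a source. Otherwise it would be a straight line, with gain $G=-2\mu L'$ over $[-L',L']$. Apply Lemma 3.2(c)(i) at scale $L'$ with the envelope $Ct^\kappa$. It shows that such a line can exist only if $\mathcal E_{L'}$ fails for all large integers $L'$, which has probability 0.

For $K\ge1$, let $B_K$ be the set of sources $z=(x,t)$ with $0\le t<1$ that have the following property: $z$ is the first source in $\{t\ge0\}$ of a bi-infinite geodesic $\gamma$ satisfying
$$|\gamma(\tau)-x|\le K(1+|\tau|)^{1+\delta/2}\qquad\text{for all }\tau .$$
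Suppose that bi-infinite geodesics exist with positive probability. By Lemma 3.1(b) and invariance under integer shifts of time, some $B_K$ is nonempty with positive probability. This set is stationary under translations of $\mathbb R^m$, so it has a positive intensity.

For large $L$, every point of $B_K$ in $[0,L)^m\times[0,1)$ is counted by $N_L$. Hence $\mathbb EN_L/L^m$ is bounded away from 0. This contradicts Lemma 3.6 and proves Theorem 2.2.

**4. Geometry of the geodesics.** We now prove Lemma 3.2.

4.1. *Moments of the lower tail.* Put $Y(t):=(\mu t-T_t)^+$ and fix $p\ge2/\varepsilon$. For an integer $K$, concatenation shows that $Y(t)$ is at most a sum of $K$ independent copies of $Y(t/K)$. The inequality of Rosenthal (1970) for nonnegative summands gives
$$\|Y(t)\|_p\le C_p\big(K\sigma(t/K)+K^{1/p}\|Y(t/K)\|_p\big).$$
Choose $K\ge2$ with $C_pK^{1/p-\varepsilon}\le1/2$, and let $\rho(t):=\|Y(t)\|_p/\psi(t)$. For $t\ge K$ we have $\psi(t/K)\le K^{-\varepsilon}\psi(t)$, and so
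$$\rho(t)\le C_pK+\tfrac12\rho(t/K).$$
For $1\le t<K$ we have $\rho(t)\le\mu K$. By induction,
$$\|Y(t)\|_p\le C(p,\varepsilon,\mu)\,\psi(t)\qquad\text{for all }t\ge1. \tag{10}$$
Taking $p=2/\varepsilon$ proves part (a).

Next apply (10), with $p$ large, to the $O(L^{6d})$ pairs of points of $\mathbb Z^d\cap[-2L^3,2L^3]^d$ at distinct times. By Markov's inequality, with probability at least $1-1/L$ all these pairs satisfy $G\ge-\frac12L^\delta\psi$, where $\psi$ is evaluated at their time difference.

Now let $z,z'$ be as in (c)(i). If $t'-t\le5$, then $G(z,z')\ge-5\mu$. Otherwise choose lattice points $z_1$ and $z_2$ within $\sqrt m$ of the chord, at times in $[t+1,t+2)$ and $(t'-2,t'-1]$. Join $z$ to $z_1$ and $z_2$ to $z'$ by straight segments. Then (4) gives $G(z,z')\ge G(z_1,z_2)-C$. Since $\psi$ is increasing and $\psi\ge1$, property (c)(i) holds for large $L$ with probability at least $1-1/L$.

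4.2. *Gains inside a tube.* In this section, a tube of velocity $v$ and width $\Omega$ is a set
$$\{(x,t):|t|\le L,\ |x-x_0-vt|\le\Omega\}.$$
Fix $K\ge2$ and put $\lambda(\Omega):=H+4\Omega^2/(KL)$. We claim that, for large $L$ and all $\Omega\le L^2$,
$$\mathbb P\{\text{the tube contains a path }\pi\text{ with }G_v(\pi)\ge\lambda(\Omega)\}\le L^{-\delta}. \tag{11}$$

We may assume that $x_0=v=0$. Suppose that such a path exists and that (c)(i) holds. Join its end points to $z^\pm:=(0,\pm KL)$ by geodesics. Their durations lie between $KL/2$ and $2KL$. So by (4),
$$G(z^-,z^+)\ge\lambda(\Omega)-2L^\delta\psi(2KL)-\frac{4\Omega^2}{KL}\ge H-4KL^\delta\psi(L)\ge H/2 .$$
By (5) and Markov's inequality, this has probability at most $2\sigma(2KL)/H\le4KL^{-2\delta}$. Adding $1/L$ for the failure of (c)(i) gives (11).

Take $K=4$ and $\Omega=w$, so that $\lambda(\Omega)=2H$. If the tube contains a hub, a short path starting at the hub has gain at least $2H$. By (11), the tube contains a hub with probability at most $1/2$. The number of hubs in it is Poisson, so its mean is at most 1. The volume of the tube is a constant multiple of $Lw^m$, and part (b) follows.

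4.3. *Straightness.* Call a tube *standard* if $x_0\in\mathbb Z^m$ with $|x_0|\le L^2$, $v\in L^{-2}\mathbb Z^m$ with $|v|\le L$, and $\Omega$ is a power of 2 in $[1,L^2]$. For large $L$ there are at most $L^{6m}$ standard tubes. Put $j:=\lceil(6m+1)/\delta\rceil$ and $K:=1024j$.

By (11) and (BK), with probability at least $1-1/L$ no standard tube contains $j$ paths that collect pairwise disjoint sets of sources and each have $G_v\ge\lambda(\Omega)$. Let $\mathcal E_L$ be the intersection of this event with (c)(i).

On $\mathcal E_L$, every path $\pi$ that lies in a standard tube and collects no hub satisfies
$$G_v(\pi)\le j(\lambda(\Omega)+3H)=4jH+\frac{4j\Omega^2}{KL}. \tag{12}$$
This is the argument of Hoffmann-Jørgensen (1974). The gain accumulated along $\pi$ increases only by jumps of size at most $3H$. If (12) failed, we could therefore cut from $\pi$ $j$ consecutive pieces, each of gain at least $\lambda(\Omega)$.

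Now let $\gamma$ be a geodesic as in (c)(ii), with chord velocity $u$. Let $f(t)$ be its displacement from the chord, and choose $t_*$ maximizing $|f|$. Put
$$\Delta:=|f(t_*)|\le2L^{3/2},\qquad\theta:=\frac{f(t_*)}{2L}.$$
We may assume that $\Delta\ge\sqrt m$. Let $\pi_1$ and $\pi_2$ be the parts of $\gamma$ before and after $t_*$. By (3) and (c)(i),
$$G_{u+\theta}(\pi_1)+G_{u-\theta}(\pi_2)=G(\gamma)+4\theta\cdot f(t_*)-|\theta|^2(b-a)\ge-H+\frac{3\Delta^2}{2L}. \tag{13}$$

The path $\pi_1$ stays within $2\Delta$ of a line of velocity $u+\theta$. After rounding the parameters of that line, $\pi_1$ lies in a standard tube of width at most $8\Delta$. By (3), rounding the velocity changes the gain by at most 1 when $L$ is large. The same holds for $\pi_2$ and $u-\theta$. By (12), the left side of (13) is therefore at most
$$2+8jH+\frac{512j\Delta^2}{KL}=2+8jH+\frac{\Delta^2}{2L}.$$
Hence $\Delta^2\le(8j+3)LH$. This proves (c)(ii) and completes the proof of Lemma 3.2.

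**5. A priori bounds.** Here we prove Lemma 3.1 and the facts stated before Theorem 2.1. Nothing from Sections 3.1–3.4 or Section 4 is used.

Let $A(R)$ be the largest total strength of the sources on a curve in $\mathbb R^d$ that starts at the origin and has length at most $R$. With $p:=2d+1$, we claim that
$$\|A(R)\|_p\le CR\qquad\text{for }R\ge1, \tag{14}$$
and that the same holds when every strength is squared.

For a Poisson process of intensity $\nu$, let $N$ be the largest number of points on such a curve, and put $y:=\nu R^d$. Counting ordered $k$-tuples of points gives
$$\mathbb P(N\ge k)\le\frac{(Cy)^k}{(dk)!}\le\Big(\frac{Cy}{k^d}\Big)^k,$$
so that $\|N\|_p\le C(y^{1/d}+y^{1/p})$. Now use the inequality $W\le1+\sum_{i\ge0}2^i\mathbf 1\{W>2^i\}$, together with $\mathbb P(W>2^i)\le C2^{-3di}$. Since $3d>p$, summing over $i$ gives (14). By (1), the same tail bound holds for $W^2$.

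5.1. *Speed of the geodesics.* For $v\in\mathbb Z^m$, let $A^v$ be the functional $A$ of the process sheared by $v$. Fix $0<\delta\le1/4$. Since $p/2>m$, (14) and the Borel–Cantelli lemma show that almost surely there is a finite $K$ with
$$A^v(R)\le KR^{1+\delta}(1+|v|)^{1/2}\qquad\text{for all }R\ge1,\ v\in\mathbb Z^m. \tag{15}$$
A path of duration $t$ with $\int|\pi'|^2=E$ has a graph of length at most $t+\sqrt{tE}$. By (15), for given end points the value tends to $-\infty$ as $E\to\infty$. Only finitely many polygons then compete, so geodesics exist.

Let $\gamma$ be a bi-infinite geodesic. Constants $C_\gamma$ may depend on $\gamma$ and $K$. For $t=2^k$, put
$$v_k:=\frac{\gamma(t)-\gamma(0)}t,\qquad a_k:=1+|v_k|,\qquad E:=\int_0^t|\gamma'-v_k|^2,\qquad\rho:=1+\sqrt{E/t}.$$
Comparison with the chord shows that $E$ is at most the strength collected by $\gamma$ during $[0,t)$. Shear by an integer vector nearest to $v_k$. This part of $\gamma$, joined to the origin, then has length at most $C_\gamma\rho t$. By (15),
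$$(\rho-1)^2t\le C_\gamma(\rho t)^{1+\delta}a_k^{1/2},\qquad\text{whence}\qquad\rho\le C_\gamma t^{2\delta}a_k^{2/3}.$$

For $0\le\tau\le t$ we have $|\gamma(\tau)-\gamma(0)-v_k\tau|\le\rho t$. Taking $\tau=t/2$ gives $a_k\le a_{k-1}+C_\gamma2^{2\delta k}a_k^{2/3}$, and therefore
$$a_k^{1/3}\le a_{k-1}^{1/3}+C_\gamma2^{2\delta k}.$$
Thus both $a_k$ and $\rho$ are at most $C_\gamma t^{6\delta}$, and $|\gamma(\tau)|\le C_\gamma t^{1+6\delta}$ on $[0,t]$. Negative times are symmetric. As $\delta$ is arbitrary, Lemma 3.1(b) follows.

5.2. *Mean and variance.* Let $M_t$ be the supremum of $S(\pi)-\frac12\int|\pi'|^2$ over all paths on $[0,t]$ with $\pi(0)=0$. Classifying paths by their length, we have
$$M_t\le A(2t)+\sum_{i\ge1}\big(A(2^{i+1}t)-4^it/8\big)^+ .$$
For $t\ge1$, (14) shows that the $i$th summand has second moment at most $Ct^22^{-i(p-4)}$. Hence $\|M_t\|_2\le Ct$. The same holds for the variable $\widetilde M_t$ defined with squared strengths.

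Let $\gamma$ be a geodesic for $T_t$. Its value is nonnegative, so
$$\int|\gamma'|^2\le S(\gamma)\le2M_t,\qquad 0\le T_t\le M_t. \tag{16}$$
The function $\mathbb ET_t$ is positive, superadditive and $O(t)$. This gives the assertion about $\mu$ in Section 2.

Deleting a source lowers $T_t$ by at most its strength, and does so only if $\gamma$ collects it. The Poincaré inequality for Poisson processes and the Mecke formula [see Last and Penrose (2017)] give, for $t\ge1$,
$$\operatorname{Var}T_t\le\mathbb E\sum_{z\text{ collected by }\gamma}W_z^2\le\mathbb E(\widetilde M_t+M_t)\le Ct. \tag{17}$$

5.3. *Rate of convergence.* Put $\beta:=1/(2d)=1-\kappa$. For large $t$, let $h:=t^{\kappa}$ and let $x$ be the position at time $t$ of a geodesic for $T_{2t}$. By (16), $|x|^2\le2tM_{2t}$. So the event $\{|x|>t^{1+\beta}\}$ has probability at most $Ct^{-4\beta}$, and it contributes at most $Ct^{1-2\beta}$ to $\mathbb ET_{2t}$.

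Off this event, $x$ is within $\sqrt m\,h$ of a point $y\in h\mathbb Z^m$ with $|y|\le2t^{1+\beta}$. There are at most $Ct^{2\beta m}$ such points. Extending each half of the geodesic by a straight segment of duration $h$, we obtain
$$T_{2t}\le2mh+\max_yT((0,0),(y,t+h))+\max_yT((y,t-h),(0,2t)).$$
Both maxima are nonnegative, since $y=0$ is allowed. By shear invariance, each variable in them has mean at most $\mathbb ET_{t+h}$ and variance $\operatorname{Var}T_{t+h}$. By (17), each maximum therefore has mean at most $\mathbb ET_{t+h}+Ct^{\beta m+1/2}$. Since $\beta m+1/2=\kappa$,
$$\mathbb ET_{2t}\le2\,\mathbb ET_{t+h}+Ct^\kappa .$$

In terms of $D(t):=\mu t-\mathbb ET_t\ge0$, this gives $2D(t+t^\kappa)\le D(2t)+Ct^\kappa$. Given a large $t_0$, define $t_{i+1}:=2t$, where $t$ solves $t+t^\kappa=t_i$. Then $\frac32t_i\le t_{i+1}\le2t_i$ and
$$\frac{D(t_i)}{t_i}\le\frac{D(t_{i+1})}{t_{i+1}}+Ct_i^{-\beta}.$$
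Since $D(t)/t\to0$, summation gives $D(t_0)\le Ct_0^\kappa$. Together with (17), this proves Lemma 3.1(a).

**6. Growth of the fluctuations.** To prove Proposition 2.1, suppose that (2) fails. By (5), for every small $\varepsilon>0$ a constant multiple of $t^\varepsilon$ is then an envelope. Lemma 3.2(b), with $\delta=\varepsilon$, gives
$$\mathbb P(W>CL^{3\varepsilon})\le C/L\qquad\text{for all large }L .$$
As $\varepsilon$ is arbitrary, all moments of $W$ are finite. This proves the first assertion.

Suppose in addition that $d=2$, and take $\varepsilon=\delta=1/100$. By (16), with probability tending to 1 the geodesic from $(0,-L)$ to $(0,L)$ stays in $\{|x|\le L^{3/2},\ |t|\le L\}$. Since all moments of $W$ are finite, with probability tending to 1 this box contains no hub. By Lemma 3.2(c)(ii), the geodesic then stays within $L^{0.53}$ of the time axis.

Let $a^2:=1+L^{-0.8}$. The map $(x,t)\mapsto(ax,a^2t)$ preserves $\int|\pi'|^2$ and takes a Poisson process of intensity $a^3$ to one of intensity 1. At intensity $a^3$, the passage time from $(0,-L)$ to $(0,L)$ therefore has the law of $T_{2La^2}$. Its geodesic stays within $2L^{0.53}$ of the time axis with probability tending to 1.

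Let $\widehat T$ be the best value of a path from $(0,-L)$ to $(0,L)$ inside the box $\{|x|\le2L^{0.53},\ |t|\le L\}$. By (5) and Markov's inequality, with probability tending to 1,
$$|\widehat T-2\mu L|\le L^{0.1}\ \text{ at intensity }1,\qquad|\widehat T-2\mu L-2\mu L^{0.2}|\le L^{0.1}\ \text{ at intensity }a^3 .$$
For large $L$ these two events are disjoint. But $\widehat T$ depends only on the sources in the box, whose area is $8L^{1.53}$. The total variation distance between the two Poisson processes on the box is $O(L^{-0.8}L^{0.765})$, which tends to 0. This contradiction proves Proposition 2.1, and with it Theorem 2.1.
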